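\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title{Periodicity of joint co-tiles in $\Fp^3$:\\ the cylinder conjecture and R\'edei's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a classical theorem of R\'edei, if two sets of prime size $p$ tile $\Fp^2$ together, then one of them is a line. In 1970 R\'edei conjectured that in every tiling $F\oplus A=\Fp^3$ one of the two sets lies in a plane. We prove this conjecture for all primes. We deduce it from the strong cylinder conjecture of Ball, which we prove in every dimension: a set of $p^2$ points of $\Fp^d$ that meets each affine hyperplane in a multiple of $p$ points is a union of $p$ parallel lines. It follows that every joint co-tile for $p$ distinct one-dimensional subspaces of $\Fp^3$ has a non-zero period, and here $p$ cannot be replaced by $p-1$. It also follows that every tiling of $\Z^3$ by a tile of prime size whose differences generate $\Z^3$ is a lattice tiling. This is the three-dimensional case of a conjecture of Horak and Kim.
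\end{abstract}

\section{Introduction}

For subsets $F,A$ of an abelian group $\Gamma$, the notation $F\oplus A=\Gamma$ means that each element of $\Gamma$ is a sum of an element of $F$ and an element of $A$ in exactly one way. We then call $F$ a \emph{tile} and $A$ a \emph{co-tile} for $F$. Following Meyerovitch, Sanadhya and Solomon \cite{MSS}, a set that is a co-tile for each of $F_1,\ldots,F_k$ is called a \emph{joint co-tile}. A \emph{period} of $A$ is an element $v$ with $A+v=A$.

A central question about tilings is when the tiling equations force periods. Every co-tile of a finite subset of $\Z$ is periodic \cite{Newman}, and every finite tile of $\Z^2$ has a periodic co-tile \cite{Bh}. In $\Z^d$, all joint co-tiles for $d$ independent tiles are periodic \cite{MSS}. If $d-1$ independent tiles have a joint co-tile then they have a periodic one; this was shown in \cite{MSS} under an extra hypothesis, which Tan and Zhang removed \cite{TZ1}. In contrast, there are single tiles without periodic co-tiles in high dimensions \cite{GT}. According to recent preprints such tiles exist already in $\Z^3$ \cite{OAI}, where tiling is moreover undecidable \cite{DL}.

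The positive results above move the problem to a finite quotient of $\Z^d$, and give no information about what happens there. As noted in \cite[\S 8.2]{MSS}, the remaining difficulty is to understand the tilings of finite abelian groups. A basic case is $\Fp^d$ with $p$ prime, which by a theorem of Szegedy \cite{Szegedy} governs all tilings of $\Z^d$ by tiles of prime size. R\'edei described the tilings of $\Fp^2$, and in 1970 he conjectured a description for $\Fp^3$ \cite{Redei}. In this paper we prove his conjecture, by way of a periodicity theorem that holds inside the finite group.

\begin{definition}
A set $A\subseteq\Fp^d$ is a \emph{cylinder} if it has a non-zero period, or equivalently if it is a union of parallel lines. It is \emph{$p$-divisible} if $|A\cap H|$ is divisible by $p$ for every affine hyperplane $H$.
\end{definition}

A cylinder with $p^2$ points is $p$-divisible. Our main result is the converse.

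\begin{thm}\label{thm:cyl}
Let $p$ be a prime and let $d\ge2$. Every $p$-divisible set $A\subseteq\Fp^d$ with $|A|=p^2$ is a cylinder.
\end{thm}

For $d=3$ this is the \emph{strong cylinder conjecture} of Ball \cite{Ball}. Kurz and Mattheus \cite{KM} posed the version in higher dimensions, and verified the original conjecture for $p\le7$. Other work on it includes \cite{BMM,DDMS,KMNS}. Ball and Lavrauw \cite{BL} showed that a set of $p^2$ points in $\Fp^3$ that leaves at least $p$ directions undetermined is $p$-divisible. Theorem \ref{thm:cyl} therefore also settles the \emph{weak cylinder conjecture}, which is a statement about joint co-tiles:

\begin{thm}\label{thm:joint}
Every joint co-tile for $p$ distinct one-dimensional subspaces of $\Fp^3$ has a non-zero period.
\end{thm}

\begin{example}
The set $\{(x,0,0):x\in\Fp\}\cup\{(0,y,z):y\in\Fp,\ z\ne0\}$ is a joint co-tile for the $p-1$ subspaces spanned by the vectors $(1,a,0)$ with $a\neq0$. It has no non-zero period. So the number $p$ in Theorem \ref{thm:joint} is optimal.
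\end{example}

Next we state the resolution of R\'edei's conjecture. Lines and planes in $\Fp^d$ are always affine.

\begin{thm}\label{thm:redei}
If $F\oplus A=\Fp^3$, then $F$ or $A$ is contained in a plane. More precisely, if $|F|=p$ and $F$ is not contained in a plane, then $A$ is a plane.
\end{thm}

To our knowledge, the conjecture had been established only for $p\le13$, with the help of computers \cite{SW,Szabo}. The analogous statement in $\Fp^4$ is false for every $p\ge5$, see Section \ref{sec:further}.

Horak and Kim \cite{HK} conjectured that a tile of prime size whose differences generate $\Z^d$ admits only lattice tilings, and they proved this for tiles of size at most $7$. Theorem \ref{thm:redei} gives the case $d=3$.

\begin{cor}\label{cor:Z3}
Suppose that $F\subset\Z^3$ has prime size and that $F-F$ generates $\Z^3$. Then every co-tile for $F$ is a coset of a subgroup of $\Z^3$.
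\end{cor}

Here is the idea of the proof of Theorem \ref{thm:cyl} for $d=3$. We multiply the equations of all planes $\pi$ of projective space, with exponents $|A\cap\pi|/p-1$. The resulting rational function turns out to be a sum of reciprocals of linear forms, one for each plane that misses $A$. There are fewer than $p^2/2$ such planes. Hence the leading Taylor term $\Phi$ of this function at a point of $A$ has fewer than $p^2/2$ independent partial derivatives. On the other hand, $\Phi$ is a product of $p-1$ linear forms. If $A$ contains no line, we attach to each factor a special differential operator that annihilates $\Phi$, and we show that these operators force more than $p^2/2$ independent derivatives.

Section \ref{sec:prelim} collects the tools that we use. In Section \ref{sec:pf} we prove the partial fraction identity. The differential operators are constructed in Section \ref{sec:curve}, and the lower bound on the number of derivatives is proved in Section \ref{sec:apolar}. In Section \ref{sec:main} we combine these to prove Theorem \ref{thm:cyl}. Section \ref{sec:tilings} contains the proofs of Theorems \ref{thm:joint} and \ref{thm:redei} and of Corollary \ref{cor:Z3}. We close with comments and questions in Section \ref{sec:further}.

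\section{Preliminaries}\label{sec:prelim}

Let $K$ be an algebraic closure of $\Fp$. A \emph{form} is a homogeneous polynomial, and a point or a line is \emph{rational} if it is defined over $\Fp$. We often use the fact that a polynomial of degree less than $p$ that vanishes on all of $\Fp^d$ is zero.

A non-zero linear form $\xi$ on $\Fp^d$ is \emph{equidistributed} on $X\subseteq\Fp^d$ if it takes each value exactly $|X|/p$ times on $X$. The \emph{power sums} of $X$ are the forms $P^X_j(\xi)=\sum_{x\in X}\xi(x)^j$ in the variable $\xi$.

\begin{lemma}\label{lem:power}
\begin{enumerate}[label=(\alph*)]
\item If $F\oplus A=\Fp^d$, then every $\xi\ne0$ is equidistributed on $F$ or on $A$.
\item If $|A|=p^2$ and $\xi$ is equidistributed on $A$, then $P_j^A(\xi)=0$ for all $j\ge1$.
\item If $|A|=p^2$ and the forms $P_1^A,\ldots,P_{p-1}^A$ are zero, then $A$ is $p$-divisible.
\end{enumerate}
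\end{lemma}

\begin{proof}
The sums of $e^{2\pi i\xi(x)/p}$ over $F$ and over $A$ have product zero, and such a sum vanishes only if $\xi$ is equidistributed. This gives (a). In (b) each value of $\xi$ occurs $p$ times. For (c), the number of $x\in A$ with $\xi(x)=c$ is congruent to $\sum_{x\in A}\big(1-(\xi(x)-c)^{p-1}\big)$ modulo $p$.
\end{proof}

The next two theorems, as well as Theorem \ref{thm:SV}, are needed only in Section \ref{sec:tilings}.

\begin{thm}[R\'edei--Megyesi \cite{Redei}]\label{thm:RM}
Let $p$ be odd, and let $X\subset\Fp^2$ be a set of $p$ points that is not a line. Then $X$ determines at least $(p+3)/2$ directions. Equivalently, up to scalars at most $(p-1)/2$ linear forms are injective on $X$.
\end{thm}

For subspaces $E,E'$ of the algebra of functions from a finite set to $\Fp$, let $EE'$ be the span of all products, and let $\operatorname{St}(E)=\{u:uE\subseteq E\}$. The latter is a subalgebra, so it is spanned by the indicators of the parts of a partition.

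\begin{thm}[Kneser's theorem for codes, Mirandola--Z\'emor \cite{MZ}]\label{thm:kneser}
If $E$ and $E'$ contain the constants, then $\dim EE'\ge\dim E+\dim E'-\dim\operatorname{St}(EE')$.
\end{thm}

\subsection{Plane curves}

\begin{thm}[St\"ohr--Voloch \cite{SV}]\label{thm:SV}
An irreducible curve in $\PP^2(K)$ of degree $\delta$, where $1<\delta<p$, has at most $\delta(\delta+p-1)/2$ rational points.
\end{thm}

This is usually stated for curves defined over $\Fp$. Any other irreducible curve has at most $\delta^2$ rational points, by B\'ezout's theorem applied to the curve and a conjugate.

We fix a representative vector for each point of a projective plane. A finite set $T$ of points is \emph{independent in degree $e$} if every function on $T$ is the restriction of a form of degree $e$. The following facts are classical, and we recall their proofs.

\begin{lemma}\label{lem:curves}
Let $X$ be a reduced plane curve of degree $\delta$ over an algebraically closed field.
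\begin{enumerate}[label=(\alph*)]
\item If $\delta\ge2$, the set of singular points of $X$ is independent in degree $\delta-2$.
\item If $X$ is irreducible and a finite set $T\subset X$ is not independent in degree $e$, then $|T|\ge\delta(e-\delta+3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use duality on curves, see \cite[III.7]{Hart}. The dualizing sheaf of $X$ is $\omega_X=\cO_X(\delta-3)$, and every section of $\cO_X(e)$ comes from a form of degree $e$.

(a) Let $\nu:\tilde X\to X$ be the normalization and let $\mathfrak c\subseteq\cO_X$ be the conductor. The support of $\cO_X/\mathfrak c$ is the singular set, and $\nu_*\omega_{\tilde X}=\mathfrak c\,\omega_X$. Hence
\[
H^1(X,\mathfrak c(\delta-2))=H^1(\tilde X,\omega_{\tilde X}\otimes\nu^*\cO(1))=0,
\]
since $\nu^*\cO(1)$ has positive degree on each component. So the forms of degree $\delta-2$ map onto $H^0(\cO_X/\mathfrak c)$.

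(b) The ideal sheaf $\mathcal I$ of $T$ in $X$ satisfies $H^1(X,\mathcal I(e))\ne0$. By duality there is a non-zero map $\mathcal I(e)\to\omega_X$. Both sheaves are torsion free of rank one, so this map is injective with finite cokernel. Comparing Euler characteristics gives $\delta e-|T|\le\delta(\delta-3)$.
\end{proof}

\subsection{Apolarity}\label{sub:apolarity}

Let $W$ be a three-dimensional vector space over $K$, and let $S=\Sym W=\bigoplus_j S_j$. An element $D\in S$ is a polynomial function on $W^*$. It also acts on the polynomials on $W$ as a differential operator with constant coefficients, and we write $D\circ\Phi$ for this action. For $j<p$ the action is a perfect pairing between $S_j$ and the forms of degree $j$ on $W$, and
\begin{equation}\label{eq:pair}
D\circ y^j=j!\,D(y)\qquad(D\in S_j,\ y\in W^*).
\end{equation}

Let $\Phi$ be a non-zero form on $W$ of degree $n<p$, and put $I=\Phi^\perp=\{D:D\circ\Phi=0\}$. Then $S/I$ is a graded Artinian Gorenstein algebra with socle in degree $n$. Its Hilbert function $h(j)=\dim(S/I)_j$ satisfies $h(j)=h(n-j)$. If $q_1\le q_2\le\cdots$ are the degrees of the minimal generators of $I$, then the minimal free resolution of $S/I$ is self-dual, of the form
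\begin{equation}\label{eq:res}
0\to S(-n-3)\to\bigoplus_i S(q_i-n-3)\to\bigoplus_i S(-q_i)\to S.
\end{equation}
In particular, the entries of the leftmost map are minimal generators of $I$, so none of them is zero. See \cite[Chapter 21]{Eis} and \cite{IK}.

We also use the Hilbert--Burch theorem \cite[Theorem 20.15]{Eis} in the following form. If the maximal minors of a homogeneous $a\times(a-1)$ matrix have no common factor and generate a proper ideal $J$, then the matrix and its signed minors form a free resolution of $S/J$. In that case $J$ is the saturated ideal of a finite subscheme of the plane $\PP(W^*)$.

\section{The partial fraction identity}\label{sec:pf}

In Sections \ref{sec:pf}--\ref{sec:apolar} the prime $p$ is odd. Let $V=\Fp^4$, and consider the points, lines and planes of the finite projective space $\PP(V)$. We allow multiplicities, because later we will project from higher dimensions.

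\begin{definition}
A \emph{divisible weight} is a function $f:\PP(V)\to\Z_{\ge0}$ with total sum $p^2$ whose sum over each plane is divisible by $p$. The \emph{weight} of $X\subseteq\PP(V)$ is $f(X)=\sum_{x\in X}f(x)$, and $X$ is \emph{empty} if $f(X)=0$.
\end{definition}

Fix a divisible weight $f$, and let $\cZ$ be the set of empty planes. For each plane $\pi$ choose an equation $L_\pi\in V^*$, and put
\[
g(\pi)=f(\pi)/p-1.
\]
Thus $g=-1$ on $\cZ$, and $g\ge0$ elsewhere. Related weight functions and dual configurations were used to study the cylinder conjecture in \cite{BMM,DDMS,KM}.

\begin{lemma}\label{lem:count}
For every line $\ell$ and every point $v$,
\begin{equation}\label{eq:count}
\sum_{\pi\supset\ell}g(\pi)=f(\ell)-1,\qquad \sum_{\pi\ni v}g(\pi)=pf(v)-1,\qquad\sum_\pi g(\pi)=-1.
\end{equation}
Moreover, $|\cZ|\le1+\frac12\big(\sum_vf(v)^2-p\big)$.
\end{lemma}

\begin{proof}
The three sums have $p+1$, $p^2+p+1$ and $p^3+p^2+p+1$ terms. The corresponding sums of $f(\pi)$ are $p^2+pf(\ell)$, $(p+1)p^2+p^2f(v)$ and $(p^2+p+1)p^2$. This gives \eqref{eq:count}. It follows that
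\[
\sum_\pi g(\pi)(g(\pi)+1)=\frac1p\sum_vf(v)\sum_{\pi\ni v}g(\pi)=\sum_vf(v)^2-p.
\]
The left side is at least $2\sum_{\pi\notin\cZ}g(\pi)=2(|\cZ|-1)$.
\end{proof}

For a point $v$ define the form $Q_v=\sum_{\pi\ni v}g(\pi)L_\pi^{p-1}$ on $V$.

\begin{lemma}\label{lem:vertex}
\begin{enumerate}[label=(\alph*)]
\item We have $Q_v(v)=0$. If $y\ne v$ is a point and $\ell$ is the line through $v$ and $y$, then $Q_v(y)=-f(\ell)$ in $\Fp$.
\item The form $Q_v$ is divisible by $L_z$ for every empty plane $z$ through $v$.
\item If $f(v)=0$ and some line through $v$ has weight at least $p$, then every line through $v$ has weight divisible by $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The value $Q_v(y)$ is the sum of $g$ over the planes that contain $v$ but not $y$, so (a) follows from \eqref{eq:count}. By (a), $Q_v$ vanishes at all rational points of an empty plane through $v$, which gives (b). In (c), the first identity in \eqref{eq:count} shows that the positive values of $g$ on planes through $v$ add up to at least $p-1$. By the second identity, at least $p$ empty planes pass through $v$. So $Q_v=0$ by (b), and we conclude by (a).
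\end{proof}

\begin{thm}[Partial fraction identity]\label{thm:pf}
There are constants $c_z\in\Fp\setminus\{0\}$, for $z\in\cZ$, such that
\begin{equation}\label{eq:pf}
R:=\prod_\pi L_\pi^{g(\pi)}=\sum_{z\in\cZ}\frac{c_z}{L_z}.
\end{equation}
These constants satisfy
\begin{equation}\label{eq:dep}
\sum_{z\in\cZ}c_zL_z^{p-2}=0.
\end{equation}
\end{thm}

\begin{proof}
The rational function $R$ is homogeneous of degree $-1$, and its only poles are simple poles along the empty planes. Let $z\in\cZ$. Restrict $L_zR$ to $z$, and group its factors according to the line $\ell=\pi\cap z$. The equation of $\ell$ appears with exponent $\sum_{\pi\supset\ell,\,\pi\ne z}g(\pi)=f(\ell)=0$. So the restriction is a non-zero constant $c_z\in\Fp$. Now $R-\sum_zc_z/L_z$ has no poles and is homogeneous of degree $-1$, hence it is zero.

For \eqref{eq:dep} we use the derivation $\theta=\sum_iX_i^p\,\partial/\partial X_i$, familiar from \cite{SV}, where the $X_i$ are coordinates on $V$. Every $L\in V^*$ satisfies $\theta L=L^p$. Applying $\theta$ to \eqref{eq:pf} gives
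\[
R\cdot\sum_\pi g(\pi)L_\pi^{p-1}=-\sum_{z\in\cZ}c_zL_z^{p-2}.
\]
By \eqref{eq:count}, the value of $\sum_\pi g(\pi)L_\pi^{p-1}$ at a rational point $v$ is $-1-(pf(v)-1)=0$. So this form is zero.
\end{proof}

\section{The empty lines of a plane lie on a curve of small degree}\label{sec:curve}

We begin with a consequence of Lemma \ref{lem:curves}(a) for curves that need not be reduced.

\begin{lemma}\label{lem:multiple}
Let $N$ be a non-zero ternary form over $K$ of degree $n<p$, and let $2\le r\le n$. Let $T$ be a finite set of points at which $N$ has multiplicity at least $r$. Suppose that there are non-zero constants $\lambda_q$ such that $\sum_{q\in T}\lambda_qD(q)=0$ for every form $D$ of degree $n-r$. Then there is a form $G$ that vanishes on $T$ and satisfies $G^r\mid N$.
\end{lemma}

\begin{proof}
Let $M=\sum_{|\alpha|=r-2}\tau_\alpha\,\partial^\alpha N\in K[\tau,X]$, where the $\tau_\alpha$ are new variables. By Euler's identity, the derivatives of $N$ of order at most $r-2$ lie in the ideal generated by those of order $r-2$. In particular $M\neq0$. Write $M=M_1M_2$, where $M_1$ is the product of the irreducible factors that occur exactly once. Since $M$ is linear in $\tau$, we have $M_2\in K[X]$. Let $G$ be the product of the distinct irreducible factors of $M_2$.

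Let $H$ be one of these factors, and let $a$ be its exponent in $N$. Then $H^2$ divides all derivatives of $N$ of order at most $r-2$. As $\deg H<p$, some partial derivative $\partial$ has $\partial H\ne0$. As $a<p$, the exponent of $H$ in $\partial^jN$ is exactly $a-j$ for $0\le j\le a$. Taking $j=\min(a,r-2)$ shows that $a\ge r$. Hence $G^r\mid N$.

Suppose that the set $T'=\{q\in T:G(q)\ne0\}$ is non-empty. As a form in $X$ over $K(\tau)$, the polynomial $M_1$ is squarefree of degree less than $p$. It therefore defines a reduced curve over the algebraic closure of $K(\tau)$. Since $M$ has multiplicity at least $2$ on $T$, the points of $T'$ are singular points of this curve. By Lemma \ref{lem:curves}(a), some form $D$ of degree $\deg_XM_1-2$ is non-zero at exactly one point of $T'$. Then $DM_2$ has degree $n-r$ and is non-zero at exactly one point of $T$. This contradicts the hypothesis, which remains valid over any extension of $K$.
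\end{proof}

We return to the divisible weight $f$. For a plane $\pi$ let $V_\pi\subset V$ be the corresponding three-dimensional subspace. Each line $\ell\subset\pi$ has an equation $L_\ell\in V_\pi^*$, which we view as a point of the dual plane.

\begin{prop}\label{prop:G}
Let $\pi$ be a plane of weight $rp$ with $2\le r\le p-1$, and suppose that $\pi$ contains a line whose weight is not divisible by $p$. Then there is a form $G_\pi$ on $V_\pi^*\otimes K$, of degree at most $(p-1)/r$, such that for every line $\ell\subset\pi$:
\begin{enumerate}[label=(\alph*)]
\item if $f(\ell)=0$, then $G_\pi(L_\ell)=0$;
\item if $p\nmid f(\ell)$, then $G_\pi(L_\ell)\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T$ be the set of empty lines in $\pi$. Define a form on $V_\pi^*$ by
\[
N(\xi)=\sum_{x\in\pi}f(x)\,\xi(x)^{p-1}.
\]
Then $N(L_\ell)=-f(\ell)$ for every line $\ell\subset\pi$, so $N\ne0$. It suffices to verify the two hypotheses of Lemma \ref{lem:multiple}, with $n=p-1$. Indeed, (b) then holds because $G_\pi$ divides $N$.

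\emph{The multiplicities.} Let $\ell\in T$. The sum of $g$ over the planes through $\ell$ is $-1$, and $g(\pi)=r-1$. So at least $r$ empty planes contain $\ell$. By Lemma \ref{lem:vertex}(b), for every point $v\in\ell$ the restriction of $Q_v$ to $V_\pi$ is divisible by $L_\ell^r$. Fix a determinant on $V_\pi$. Then
\[
Q_v(y)=N\big(\det(v,y,\cdot)\big)\qquad(y\in V_\pi)
\]
as forms in $y$, because both sides have degree $p-1$ and agree at all rational $y$. The map $y\mapsto\det(v,y,\cdot)$ identifies $\PP(V_\pi/v)$ with the line $v^\perp$ of the dual plane. So the restriction of $N$ to $v^\perp$ vanishes to order at least $r$ at $L_\ell$. This holds for $p+1$ distinct lines $v^\perp$ through $L_\ell$. A non-zero Taylor term of degree less than $r$ cannot vanish on that many lines, so $N$ has multiplicity at least $r$ at $L_\ell$.

\emph{The linear relation.} Choose $w\in V$ with $L_\pi(w)=1$. For $z\in\cZ$ the line $z\cap\pi$ belongs to $T$, and $L_z|_{V_\pi}=a_zL_{z\cap\pi}$ for some $a_z\in\Fp\setminus\{0\}$. For $\ell\in T$ put
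\[
\lambda_\ell=\sum_{z\in\cZ,\ z\supset\ell}c_z\,L_z(w)^{r-1}a_z^{-r}.
\]
Evaluate \eqref{eq:pf} at $y+\tau w$, with $y$ a variable in $V_\pi$, and compare the coefficients of $\tau^{r-1}$. Using \eqref{eq:count} we obtain
\[
c\prod_{\ell\subset\pi}L_\ell^{f(\ell)-r}=\sum_{\ell\in T}\frac{\lambda_\ell}{L_\ell^r}
\]
for some constant $c\ne0$. The left side has a pole along every $\ell\in T$, so all the $\lambda_\ell$ are non-zero. Now do the same with \eqref{eq:dep}. Since $\binom{p-2}{r-1}\ne0$ in $\Fp$ and $a_z^{p-1}=1$, we get $\sum_{\ell\in T}\lambda_\ell L_\ell^{p-1-r}=0$. By \eqref{eq:pair}, it follows that $\sum_{\ell\in T}\lambda_\ell D(L_\ell)=0$ for every form $D$ of degree $p-1-r$.
\end{proof}

\section{Products of linear forms with many derivatives}\label{sec:apolar}

This section uses only the notation of Section \ref{sub:apolarity}. Write $n=p-1=2t$. For a non-zero $l\in W^*$, the kernel of $l$ is a two-dimensional subspace of $W$. A non-zero form in the subring $\Sym(\ker l)\subset S$ is a product of linear factors, and it defines a union of lines through the point $l$ of $\PP(W^*)$.

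\begin{prop}\label{prop:apolar}
Let $\Phi=l_1^{m_1}\cdots l_s^{m_s}$ have degree $n$, where $s\ge2$, all $m_j\ge1$, and the $l_j\in W^*$ are pairwise non-proportional. Suppose that for every $j$ there is a form $G_j\in\Sym(\ker l_j)$ such that
\[
G_j\circ\Phi=0,\qquad\deg G_j\le\frac{n}{m_j+1},\qquad G_j(l_i)\ne0\ \text{ for all }i\ne j.
\]
Then $\dim S/\Phi^\perp\ge(p^2+1)/2$.
\end{prop}

The following lemma belongs to the theory of Gorenstein algebras of codimension three developed in \cite{Stanley} and \cite[Chapter 5]{IK}. We prove the precise version that we need.

\begin{lemma}\label{lem:scheme}
Let $\Phi\ne0$ have degree $n=2t$, let $I=\Phi^\perp$, and let $h$ be the Hilbert function of $S/I$. Suppose that $I$ contains two coprime forms of degree at most $t$, and that $h(j_0)\le2j_0$ for some $0\le j_0\le t$. Then there is a finite subscheme of $\PP(W^*)$, of length at most $2t$, whose saturated ideal $J$ is contained in $I$ and contains every form in $I$ of degree at most $t$.
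\end{lemma}

\begin{proof}
Put $u(j)=h(j)-h(j-1)$. Call the basis elements of $\bigoplus_iS(q_i-n-3)$ in \eqref{eq:res} \emph{relations}. Let $a(j)$ be the number of minimal generators of $I$ of degree at most $j$, and $b(j)$ the number of relations of degree at most $j$. Then $u(j)=j+1$ for $0\le j<q_1$, and \eqref{eq:res} gives
\begin{equation}\label{eq:second}
u(j)-u(j-1)=1-a(j)+b(j)\qquad(0\le j\le t+1).
\end{equation}
We make two observations.

(i) \emph{If $q_1\le j\le t+1$, then $u(j)\le u(j-1)$.} The leftmost map in \eqref{eq:res} has no zero entries. Hence any proper subset of the relations gives syzygies that are independent over $S$. Since $q_1\le t$, some relation has degree at least $t+3$. So the relations of degree at most $j$ give $b(j)$ independent syzygies among $a(j)\ge1$ generators. Therefore $b(j)\le a(j)-1$.

(ii) \emph{If $j\in\{t,t+1\}$ and $u(j)=u(j-1)$, then $u(j)\le0$.} In this case the syzygies in (i) form an $a(j)\times(a(j)-1)$ matrix of full rank. Its vector of signed maximal minors equals $\rho$ times the vector of generators of degree at most $j$, for some non-zero rational function $\rho$. These generators have no common factor, so $\rho$ is a polynomial. Its degree is the sum of the degrees of the $b(j)$ relations minus the sum of the degrees of the $a(j)$ generators. Summing \eqref{eq:second} from $0$ to $j$ shows that this difference is $-u(j)$.

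Since $h(j_0)\le 2j_0$, we have $u(i)\le1$ for some $1\le i\le j_0$. Then $i\ge q_1$, so by (i) we have $u\le1$ on $[i,t]$. Hence $h(t)\le2t$. The symmetry of $h$ gives $u(t+1)=-u(t)$, so $u(t)\ge0$ by (i). There are two cases.

Suppose that $u(t)=0$. Then (ii) applies with $j=t+1$, and $\rho$ is a constant. Let $J$ be the ideal generated by the forms in $I$ of degree at most $t+1$. By the Hilbert--Burch theorem, $J$ is the saturated ideal of a finite scheme. The Hilbert function of $S/J$ agrees with $h$ up to degree $t+1$, and by its resolution its second difference vanishes from that degree on. So the scheme has length $h(t)\le2t$.

Suppose that $u(t)>0$. By (i) and (ii), $u(t-1)>u(t)$. Hence $t\ge2$ and $u\ge2$ on $[1,t-1]$. As $h(t)\le2t$, this forces $h(j)=2j+1$ for $j<t$ and $h(t)=2t$. In particular $I$ contains a non-zero quadric $Q$. The Hilbert function of $S/(Q)$ is $2j+1$, so the forms in $I$ of degree at most $t$ generate an ideal $J=(Q,Q')$ with $\deg Q'=t$. By hypothesis $Q$ and $Q'$ are coprime. So $J$ is the saturated ideal of a complete intersection of length $2t$.
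\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apolar}]
If $h(j)\ge2j+1$ for all $0\le j\le t$, then by symmetry $\dim S/\Phi^\perp\ge2t^2+2t+1=(p^2+1)/2$. Assume, for a contradiction, that this inequality for $h$ fails for some $j$.

The forms $G_j$ have degree at most $t$. A common factor of $G_1$ and $G_2$ would vanish at $l_2$, whereas $G_1(l_2)\ne0$. So Lemma \ref{lem:scheme} gives a finite scheme $\Delta$ of length at most $n$, whose ideal lies in $\Phi^\perp$ and contains every $G_j$. We will show that $\Delta$ has length at least $n+1$. The reason is easiest to see when $\Delta$ is reduced: a suitable point of $\Delta$ then has at least $m_j$ other points of $\Delta$ on the line that joins it to $l_j$.

Choose $w_0\in W$ that vanishes at no point of $\Delta$. Setting $w_0=1$, we map forms to the coordinate ring $\cO=\prod_\gamma\cO_\gamma$ of $\Delta$, where the $\cO_\gamma$ are its local rings. Since the ideal of $\Delta$ lies in $\Phi^\perp$, there is a linear functional $\varphi\ne0$ on $\cO$ such that
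\[
\varphi(D)=D\circ\Phi\qquad(D\in S_n).
\]
Fix a point $\gamma$ such that the restriction $\varphi_\gamma$ of $\varphi$ to $\cO_\gamma$ is non-zero. Let $\mathfrak m$ be the maximal ideal of $\cO_\gamma$, and let $e\ge0$ be maximal with $\varphi_\gamma(\mathfrak m^e)\neq0$. Then $e+1\le\dim\cO_\gamma\le n$. The two-dimensional space $M=\ker\gamma\subset W$ generates $\mathfrak m$, so $\varphi_\gamma$ is non-zero on $\Sym^eM$. As $e<p$, there is a binary form $\Psi\ne0$ of degree $e$ on $M$ with
\[
\varphi_\gamma(D)=D\circ\Psi\qquad(D\in\Sym^eM).
\]

All the $G_i$ vanish at $\gamma$, so $\gamma$ is different from every $l_j$. Let $\Lambda_j$ be the line through $\gamma$ and $l_j$, and let $w_j\in M\cap\ker l_j$ be its equation. The form $G_j$ vanishes on all of $\Lambda_j$, so $\Lambda_j$ contains no $l_i$ with $i\ne j$. Thus \emph{the lines $\Lambda_1,\ldots,\Lambda_s$ are distinct}. Let $n_j$ be the sum of $\dim\cO_{\gamma'}$ over the points $\gamma'\ne\gamma$ of $\Delta$ on $\Lambda_j$.

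We claim that
\begin{equation}\label{eq:claim}
w_j^{e-i}\circ\Psi=0\qquad\text{whenever }0\le i\le e\text{ and }i<m_j-n_j.
\end{equation}
We must show that $\varphi_\gamma(w_j^{e-i}B)=0$ for every $B\in\Sym^iM$. Write $G_j=w_j^aG'$ with $w_j\nmid G'$. Then $G'$ is a unit in $\cO_\gamma$, and $G'=0$ in $\cO_{\gamma'}$ for every $\gamma'\notin\Lambda_j$. If $e-i\ge a$, then $w_j^{e-i}=0$ in $\cO_\gamma$ and there is nothing to prove. Otherwise
\[
\deg(w_j^{e-i}G')<\deg G_j\le\frac n{m_j+1}\le n-m_j+1\le n-n_j-i.
\]
Multiply $w_j^{e-i}G'$ by a power of an element of $\ker l_j$ that does not vanish at $\gamma$, to get a form $E\in\Sym(\ker l_j)$ of degree $n-n_j-i$. This degree exceeds $n-m_j$, so
\[
E\circ\Phi=l_j^{m_j}\cdot\big(E\circ(\Phi/l_j^{m_j})\big)=0.
\]
Let $C$ be a product of $n_j$ linear forms that is non-zero at $\gamma$ and is zero in $\cO_{\gamma'}$ for all the other points $\gamma'$ of $\Delta$ on $\Lambda_j$. The form $BCE$ has degree $n$. It is zero in all local rings except $\cO_\gamma$, where it is a unit times $w_j^{e-i}B$. Since $\varphi_\gamma(\mathfrak m^{e+1})=0$, the number $\varphi(BCE)=BCE\circ\Phi=0$ is a non-zero multiple of $\varphi_\gamma(w_j^{e-i}B)$. This proves \eqref{eq:claim}.

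Put $\mu_j=\max(m_j-n_j,0)$. Since $\Psi\ne0$, \eqref{eq:claim} shows that $\mu_j\le e$ and that $w_j^{e-\mu_j+1}\circ\Psi=0$. So $\Psi$ is divisible by the $\mu_j$-th power of the linear form on $M$ that vanishes at $w_j$. The $w_j$ are pairwise non-proportional, hence $\sum_j\mu_j\le e$. We conclude that
\[
\dim\cO\ge\dim\cO_\gamma+\sum_jn_j\ge1+\sum_j(\mu_j+n_j)\ge1+\sum_jm_j=n+1,
\]
which is the desired contradiction.
\end{proof}

\section{From $p$-divisibility to periodicity}\label{sec:main}

The last three sections combine to produce a heavy line.

\begin{prop}\label{prop:line}
Let $p$ be odd, and let $f$ be a divisible weight with at most $(p^2-1)/2$ empty planes. Then every point $x$ with $f(x)=1$ lies on a line of weight at least $p$.
\end{prop}

\begin{proof}
Suppose that all lines through $x$ have weight between $1$ and $p-1$. A plane $\pi$ through $x$ then has positive weight at most $1+(p+1)(p-2)<p^2$, so $0\le g(\pi)\le p-2$. Let $\pi_1,\ldots,\pi_s$ be the planes through $x$ with $m_j:=g(\pi_j)>0$. By \eqref{eq:count} we have $\sum_jm_j=p-1=n$, and so $s\ge2$.

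View $x$ as a vector, and write $V\otimes K=Kx\oplus W$. We identify $W^*$ with the space of linear forms that vanish at $x$. Put $l_j=L_{\pi_j}\in W^*$ and $\Phi=\prod_jl_j^{m_j}$. For $z\in\cZ$ we have $L_z(x)\ne0$. Let $y_z\in W^*$ be the restriction of $L_z/L_z(x)$ to $W$, and let $b_z=c_z/L_z(x)$.

Expand $R(x+w)$ as a power series in $w\in W$. According to the product in \eqref{eq:pf}, the lowest term is $c\,\Phi$ for some $c\ne0$. According to the sum, the term of degree $i$ is $(-1)^i\sum_zb_zy_z^i$. By \eqref{eq:pair}, every polynomial $D\in S$ of degree at most $n$ therefore satisfies
\[
n!\sum_{z\in\cZ}b_zD(y_z)=c\,D_n\circ\Phi,
\]
where $D_n$ is the homogeneous part of degree $n$. If $D$ has degree $i\le n$, we may apply this to $DD'$ for all $D'\in S_{n-i}$. This yields:
\begin{itemize}
\item[$(*)$] If $D\in S$ has degree $i\le n$ and vanishes at every $y_z$, then $D_i\in\Phi^\perp$.
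\end{itemize}
Choose forms that represent a basis of $S/\Phi^\perp$. By $(*)$, no non-trivial linear combination of them vanishes at every $y_z$. Hence
\begin{equation}\label{eq:upper}
\dim S/\Phi^\perp\le|\cZ|\le(p^2-1)/2.
\end{equation}

Proposition \ref{prop:G} applies to each $\pi_j$, with $r=m_j+1$. We view $G_{\pi_j}$ as a form on $V^*\otimes K$ that depends only on the restriction of its argument to $V_{\pi_j}$. Let $G_j$ be its restriction to $W^*$. Then $G_j\in\Sym(\ker l_j)$ and $\deg G_j\le n/(m_j+1)$. For $i\ne j$ the line $\pi_i\cap\pi_j$ passes through $x$, so its weight is not divisible by $p$, and $G_j(l_i)\ne0$. For $z\in\cZ$ the line $z\cap\pi_j$ is empty, so $G_{\pi_j}(L_z)=0$. Thus, restricting $G_{\pi_j}$ to the affine space $\{\xi:\xi(x)=1\}$, we get a polynomial in $\xi|_W$ that vanishes at every $y_z$ and has top homogeneous part $G_j$. By $(*)$ we have $G_j\circ\Phi=0$. Now Proposition \ref{prop:apolar} contradicts \eqref{eq:upper}.
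\end{proof}

Let $A\subseteq\Fp^d$ be $p$-divisible with $|A|=p^2$, and let $\phi:\Fp^d\to\Fp^3$ be any linear map. Embed $\Fp^3$ in $\PP(V)$ as the complement of a plane at infinity. Then $f(v)=|A\cap\phi^{-1}(v)|$, extended by zero at infinity, is a divisible weight. We call it the weight \emph{induced} by $\phi$. The next lemma lets us recover $A$ from such projections.

\begin{lemma}\label{lem:lift}
Let $p$ be odd and let $A\subseteq\Fp^d$ be $p$-divisible with $|A|=p^2$. Suppose that a linear map $\psi:\Fp^d\to\Fp^2$ maps $A$ onto a set of $p$ points that is not a line, and that the fibers $A_1,\ldots,A_p\subseteq A$ have $p$ points each. Then $A$ is a cylinder.
\end{lemma}

\begin{proof}
Let $v$ be the difference of two distinct points of $A_1$, and let $\eta$ be a linear form with $\eta(v)=0$. It suffices to show that every such $\eta$ is constant on each $A_i$, for then each $A_i$ is a line in direction $v$.

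The weight $f$ induced by $(\psi,\eta)$ is supported on parallel lines $\ell_1,\ldots,\ell_p$ of weight $p$. Let $\sigma_i=|\eta(A_i)|$ be the number of points of positive weight on $\ell_i$. We know that $\sigma_1<p$.

Let $\pi$ be a plane that contains exactly $k+1\ge2$ of these lines, among them $\ell_i$ and $\ell_j$ with $i\neq j$. Suppose that $\sigma_i<p$, and choose an affine point of weight zero on $\ell_i$. By Lemma \ref{lem:vertex}(c), the $\sigma_j$ lines that join it to the points of positive weight on $\ell_j$ have weight at least $p$ each. Since $f(\pi\setminus\ell_i)=kp$, we get $\sigma_j\le k<p$. Taking $i=1$ shows that $\sigma_j<p$ for all $j$. Consequently $\sigma_j\le k$ for every such plane $\pi$ and every $\ell_j\subset\pi$.

Fix $i$. As $\psi(A)$ is not a line, $\ell_i$ lies in at least two such planes, so it lies in one with $k\le(p-1)/2$. Let $\sigma$ be the largest value of $\sigma_j$ among the lines $\ell_j$ in this plane $\pi$, and suppose that $\sigma\ge2$. On a line attaining this maximum choose a point $y$ with $0<f(y)\le p/\sigma$. Let $\ell'$ be another of the lines $\ell_j$ in $\pi$. It has at least $p+1-\sigma$ points of weight zero, counting its point at infinity. By Lemma \ref{lem:vertex}(c), the lines that join these points to $y$ have weight at least $p$. Hence $(p+1-\sigma)(p-f(y))<f(\pi\setminus\ell')=kp$, and so
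\[
0>(p+1-\sigma)\Big(1-\frac1\sigma\Big)-\frac{p-1}2=\frac{(\sigma-2)(p+1-2\sigma)}{2\sigma}.
\]
This is impossible, because $2\le\sigma\le k\le(p-1)/2$. Therefore $\sigma_i=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
If $p=2$, then divisibility says that the four points of $A$ add up to zero, so $A$ is a plane. Let $p$ be odd. We use induction on $d$, the case $d=2$ being trivial. If $A$ lies in an affine hyperplane, then it is $p$-divisible there. So we may assume that $d\ge3$ and that $A$ lies in no affine hyperplane.

For a linear map $\phi$ let $\kappa(\phi)$ be the number of ordered pairs of distinct points of $A$ with the same image. A random non-zero linear form vanishes on a given non-zero vector with probability less than $1/p$. So some $\xi\ne0$ has $\kappa(\xi)<p^3-p$. Let $pu_c$, for $c\in\Fp$, be the sizes of its fibers in $A$. Then $\sum_cu_c=p$ and $\sum_cu_c^2=1+\kappa(\xi)/p^2<p+1$. Hence all $u_c$ are equal to $1$, and $\kappa(\xi)=p^2(p-1)$.

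A random subspace of codimension two in $\ker\xi$ contains a given non-zero vector of $\ker\xi$ with probability $(p^{d-3}-1)/(p^{d-1}-1)<p^{-2}$. Taking the quotient by a suitable such subspace, we get a surjection $\phi:\Fp^d\to\Fp^3$ with $\kappa(\phi)<p-1$. As $\kappa(\phi)$ is even, the induced weight $f$ satisfies
\begin{equation}\label{eq:coll}
\sum_vf(v)(f(v)-1)=\kappa(\phi)\le p-3.
\end{equation}
So some point has weight $1$, and by Lemma \ref{lem:count} there are at most $(p^2-1)/2$ empty planes. By Proposition \ref{prop:line}, some line $\ell\subset\Fp^3$ has weight at least $p$. Apply Lemma \ref{lem:vertex}(c) to its point at infinity: all lines parallel to $\ell$ have weight divisible by $p$. A line of weight at least $2p$ would contribute at least $2p$ to \eqref{eq:coll}. So exactly $p$ of these lines have weight $p$, and the others are empty.

Let $\psi:\Fp^d\to\Fp^2$ be $\phi$ followed by the projection along $\ell$. Since $\psi$ is onto and $A$ lies in no affine hyperplane, $\psi(A)$ is not a line. Lemma \ref{lem:lift} completes the proof.
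\end{proof}

\section{Tilings of $\Fp^3$ and of $\Z^3$}\label{sec:tilings}

The first deduction is the argument of Ball and Lavrauw \cite{BL}, phrased with power sums.

\begin{proof}[Proof of Theorem \ref{thm:joint}]
Let $A$ be a joint co-tile for the distinct subspaces $\Fp v_1,\ldots,\Fp v_p$, so that $|A|=p^2$. Let $1\le j\le p-1$. By Lemma \ref{lem:power}(a) and (b), the form $P_j^A$ vanishes at every rational $\xi$ with $\xi(v_i)=0$. So it is divisible by $p$ pairwise non-proportional linear forms, and hence it is zero. By Lemma \ref{lem:power}(c) the set $A$ is $p$-divisible, and Theorem \ref{thm:cyl} applies.
\end{proof}

For a single tile, $p$-divisibility takes more work. The idea of applying the St\"ohr--Voloch bound to a power sum of a $p$-point set goes back to Ball, G\'acs and Sziklai \cite{BGS}.

\begin{prop}\label{prop:div}
Suppose that $F\oplus A=\Fp^3$, where $|F|=p$ and $F$ is not contained in a plane. Then $A$ is $p$-divisible.
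\end{prop}

\begin{proof}
Note that $p\ge5$. We first show that $P^F_i\ne0$ for some $i$ with
\begin{equation}\label{eq:i}
1\le i\le(p+1)/3.
\end{equation}
Let $E$ be the four-dimensional space of affine functions on $F$. Suppose that $P_1^F=\cdots=P_k^F=0$, where $1\le k\le p-1$. By \eqref{eq:pair} and $|F|=p$, every function in $E^k$ has sum zero. So $E^k$ contains no indicator of a non-empty proper subset of $F$. For $j\le k$ we have $\operatorname{St}(E^j)\subseteq E^j\subseteq E^k$, hence $\operatorname{St}(E^j)$ consists of the constants. Theorem \ref{thm:kneser} now gives $3k+1\le\dim E^k\le p-1$. Thus $k+1\le(p+1)/3$, which proves \eqref{eq:i}.

Assume that $A$ is not $p$-divisible. By Lemma \ref{lem:power}(c), $P_j^A\ne0$ for some $1\le j\le p-1$. Let $P$ be a non-zero multiple of $P_j^A$ that is a form of degree $p-1$. Let $Y\ne\emptyset$ be the set of rational points of the dual projective plane at which $P\ne0$. By Lemma \ref{lem:power}(a) and (b), every $\xi\in Y$ maps $F$ bijectively onto $\Fp$. The set $Y$ has three properties.
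\begin{enumerate}[label=(\roman*)]
\item The form $P_i^F$ vanishes on $Y$, because $1\le i\le p-2$.
\item Every line contains at most $(p-1)/2$ points of $Y$. Indeed, a line through two points of $Y$ has the form $\{\xi:\xi(v)=0\}$ with $v$ rational. The image of $F$ in $\Fp^3/\Fp v$ then has $p$ points and is not a line, so Theorem \ref{thm:RM} applies.
\item We have $\sum_{\xi\in Y}P(\xi)D(\xi)=0$ for every form $D$ of degree $p-1$. Indeed, up to sign this is the sum of $PD$ over all of $\Fp^3$, which vanishes since $\deg PD<3(p-1)$.
\end{enumerate}

Take a divisor of $P_i^F$ over $K$ that vanishes on $Y$ and has minimal degree. Write it as $HH'$, with $H$ irreducible of degree $\delta$. By minimality, the set $Y'=\{\xi\in Y:H'(\xi)\ne0\}$ is non-empty. It lies on the curve $H=0$. Applying (iii) to the multiples of $H'$, we see that $Y'$ is not independent in degree $p-1-\deg H'$. As $\delta+\deg H'\le i$, Lemma \ref{lem:curves}(b) gives
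\[
|Y'|\ge\delta(p+2-i).
\]
If $\delta=1$, this contradicts (ii) and \eqref{eq:i}. If $\delta>1$, Theorem \ref{thm:SV} gives $2(p+2-i)\le\delta+p-1\le i+p-1$. So $3i\ge p+5$, contradicting \eqref{eq:i}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:redei}]
The smaller of the two sets has size $1$ or $p$, so it is enough to prove the second assertion. By Proposition \ref{prop:div} and Theorem \ref{thm:cyl}, the set $A$ has a period $v\ne0$. The images of $F$ and $A$ in $\Fp^3/\Fp v$ have $p$ points each, and they form a tiling. By Lemma \ref{lem:power}(a), each of the $p+1$ non-zero linear forms on the quotient, up to scalars, is injective on one of the two images. By Theorem \ref{thm:RM}, one of the images is a line. It cannot be the image of $F$, so $A$ is a plane.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Z3}]
Let $|F|=p$ and $F\oplus A=\Z^3$. We recall Szegedy's periodicity theorem \cite{Szegedy} with its short proof. Modulo $p$ we have
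\[
\ind_{pF}*\ind_A\equiv\ind_F^{*p}*\ind_A=p^{p-1}\equiv0.
\]
So each of the $p$-point sets $x-pF$ is contained in $A$ or is disjoint from it. Hence all elements of $p(F-F)$ are periods of $A$, and $A+p\Z^3=A$. Reducing modulo $p$ gives a tiling of $\Fp^3$ in which the image of $F$ has $p$ points and lies in no plane. By Theorem \ref{thm:redei} the image of $A$ is a plane. So $A$ is a coset of a subgroup of index $p$.
\end{proof}

\section{Further comments and questions}\label{sec:further}

\subsection{All tilings of $\Fp^3$}
Let $F\oplus A=\Fp^3$ with $|F|=p$. The tiling is now described by the dimension of the affine span of $F$. In dimension one, $F$ is a line and $A$ is any set that meets each parallel line once. In dimension two, R\'edei's planar theorem shows that $A$ meets each plane parallel to $F$ in a line. In dimension three, $A$ is a plane. In the last two cases the only further condition is that these lines, or this plane, contain no direction determined by $F$.

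\subsection{Rank four}
It is known that Theorem \ref{thm:redei} has no analogue in $\Fp^4$ for $p\ge5$, see \cite{OS}. Here is a short example. Let $H$ be the set of non-zero squares, and let $C=\{(0,0)\}\cup(H\times\{0\})\cup(\{0\}\times H)$. This set determines $(p+3)/2$ directions, so two distinct one-dimensional subspaces $L,L'\subset\Fp^2$ are co-tiles for it. For $x\in L$ choose $L_x\in\{L,L'\}$ so that both choices occur. Then $\bigcup_{x\in L}\{x\}\times L_x$ is a co-tile for $C\times C$. It remains a co-tile when its subset $L\times\{0\}$ is replaced by $L'\times\{0\}$. After this replacement, neither the tile nor the co-tile lies in an affine hyperplane.

\subsection{Divisible codes}
Suppose that a set of $p^2$ points in a projective space over $\Fp$ meets every hyperplane in a multiple of $p$ points. The average hyperplane contains fewer than $p$ of them, so some hyperplane contains none, and Theorem \ref{thm:cyl} applies. This classifies the projective $p$-ary linear codes of length $p^2$ whose weights are all divisible by $p$, in the form conjectured in \cite{KM}.

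\subsection{Tiles of size $p$ and $p^2$ in higher dimensions}
We have not proved the conjecture of Horak and Kim for $d\ge4$. There the co-tile has $p^{d-1}$ points in $\Fp^d$, and we know no substitute for Proposition \ref{prop:div}. Is every co-tile of a $p$-point set that affinely spans $\Fp^4$ a hyperplane? We also do not know whether every tile of size $p^2$ in $\Z^d$ has a periodic co-tile. This holds for $p=2$ \cite{Szegedy} and for $p=3$ \cite{TZ2}.

\end{document}
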